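# Optimal error and quantum correction for strongly coupled multipolarons in general external fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Anapolitanos and Hott proved that the ground-state energy of $N$ fermionic Fröhlich polarons in external fields equals the Pekar–Tomasevich energy up to $O(N^{82/30}\alpha^{42/23})$. Under the same hypotheses we show that, for each $N$, the difference lies between two positive constants independent of $\alpha$. We also prove a bound uniform in $N$, which is $O(N\alpha\sqrt{\log\alpha})$ for physical repulsion and bounded magnetic fields. Finally, under a spectral gap condition, we identify the limit of the difference as $\alpha\to\infty$. We verify the condition for one electron in arbitrary fields, for weakly interacting fermions, and for symmetric multipolarons without magnetic field. Minimizers of the Pekar–Tomasevich functional need not exist, be unique, or be non-degenerate.

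## 1. Results

### 1.1 Setting

Let $\nu\in\mathbb R$ and $A\in L^2_{\rm loc}(\mathbb R^3;\mathbb R^3)$. Let $V\in L^1_{\rm loc}(\mathbb R^3;\mathbb R)$ be $-\Delta$-form-bounded with relative bound zero. Put $A_\alpha(x)=\alpha A(\alpha x)$ and $V_\alpha(x)=\alpha^2V(\alpha x)$. Let $E_N(\alpha)$ be the ground-state energy of

$$
\sum_{j=1}^N\Big[(-i\nabla_j+A_\alpha(x_j))^2+V_\alpha(x_j)+\frac{\sqrt\alpha}{\sqrt2\,\pi}\int\big(a(k)e^{ikx_j}+a^*(k)e^{-ikx_j}\big)\frac{dk}{|k|}\Big]+\sum_{i<j}\frac{\nu\alpha}{|x_i-x_j|}+\int a^*(k)a(k)\,dk .
$$

The electronic space $\mathcal H$ is the antisymmetric subspace of $L^2(\mathbb R^{3N})$ (fermions, as in [AH]), the symmetric subspace, or the whole space. The physical regime is $\nu>2$.

With $D_j=-i\nabla_j+A(x_j)$, set

$$
T=\sum_j\big(D_j^2+V(x_j)\big)+\sum_{i<j}\frac{\nu}{|x_i-x_j|},\qquad S=\sum_j(D_j^2+1).
$$

Let $\mathcal Q\subset\mathcal H$ be the form domain of $S$, with norm $\|\psi\|_S=\|S^{1/2}\psi\|$. Let $\mathfrak h=L^2(\mathbb R^3;\mathbb R)$ and $G=\sqrt{4\pi}\,(-\Delta)^{-1/2}$. For $f\in\mathfrak h$, and $\psi\in\mathcal Q$ with one-particle density $\rho_\psi$, put

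$$
W_f=\sum_j(Gf)(x_j),\qquad \sigma_\psi=G\rho_\psi .
$$

Then $\langle\psi,W_f\psi\rangle=\langle f,\sigma_\psi\rangle$ and $\|\sigma_\psi\|^2=\iint\rho_\psi(x)\rho_\psi(y)|x-y|^{-1}$. The Pekar–Tomasevich energy is $\alpha^2e_N$, where

$$
e_N=\inf_{\|\psi\|=1}\mathcal E(\psi),\qquad \mathcal E(\psi)=\langle\psi,T\psi\rangle-\|\sigma_\psi\|^2 .
$$

We study the difference $\Delta_N(\alpha)=\alpha^2e_N-E_N(\alpha)$. It is nonnegative by Pekar's product ansatz.

### 1.2 Previous results

- For $N=1$ without fields, Donsker and Varadhan [DV] proved $\Delta_1=o(\alpha^2)$, and Lieb and Thomas [LT] proved $O(\alpha^{9/5})$. Brooks and Seiringer [BS] determined $\lim\Delta_1$, with a rate. This followed results for bounded domains by Frank and Seiringer [FS] and for a torus by Feliciangeli and Seiringer [FeS]. These three papers use uniqueness and non-degeneracy of the Pekar minimizer up to symmetries.
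- For $N=1$ with general fields, Griesemer and Wellig [GW] proved $O(\alpha^{9/5})$.
- For general $N$ without fields or statistics, Anapolitanos and Landon [AL] proved $O(N^3\alpha^{42/23})$. They obtained $O(N^{9/5}\alpha^{9/5})$ when $\nu>2$ and $\alpha\gtrsim N^4$, and stated as a goal an error of order $\alpha^{9/5}$ that is linear in $N$.
- Wellig [W] obtained $O(N^3\alpha^{42/23})$ for a class of external fields. Anapolitanos and Hott [AH] obtained $O(N^{82/30}\alpha^{42/23})$ for fermions in general fields.

To my knowledge, no exponent below $9/5$ was known for general $N\ge2$ or for general external fields.

### 1.3 New results

**Theorem 1 (optimal order).** For all $N,A,V,\nu$ there are constants $c,C>0$ such that
$$c\le\alpha^2e_N-E_N(\alpha)\le C\qquad\text{for all }\alpha\ge1 .$$

For the next result, let $s=1$ if $\nu>2$, and also for fermions with $\nu=2$. Let $s=7/3$ for fermions with $\nu<2$, and $s=3$ in the remaining cases.

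**Theorem 2 (uniformity in $N$).** There is $C=C(V,\nu)$ such that for all $N$, $A$ and $\alpha\ge1$,
$$\Delta_N(\alpha)\le C\big(N^s+(e_N)_+\big)\,\alpha\sqrt{\log(2\alpha)} .$$

If the magnetic field is bounded, placing the electrons in distant unit balls gives $e_N\le CN$. For such fields Theorem 2 improves both exponents of [AH]. It also achieves the goal stated in [AL], with a better power of $\alpha$.

To state the third result, define for $\varphi\in\mathfrak h$
$$h_\varphi=T-2W_\varphi,\qquad g_\varphi=h_\varphi+\|\varphi\|^2-e_N,\qquad \mathcal F(\varphi)=\inf\operatorname{spec}g_\varphi .$$
For unit vectors $\psi$,
$$\langle\psi,g_\varphi\psi\rangle=\mathcal E(\psi)-e_N+\|\varphi-\sigma_\psi\|^2, \tag{1}$$
so $\inf\mathcal F=0$. Consider the following condition.

**(G)** There is $\kappa>0$ such that $\operatorname{rank}\mathbf 1_{[0,\kappa]}(g_\varphi)\le1$ for every $\varphi\in\mathfrak h$.

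If (G) holds and $\mathcal F(\varphi)\le\kappa/2$, then $h_\varphi$ has a simple ground state $\psi$, with reduced resolvent $R$. Define a symmetric operator $K_\varphi\ge0$ on $\mathfrak h$ by
$$\langle f,K_\varphi f\rangle=4\langle W_f\psi,RW_f\psi\rangle . \tag{2}$$
Thus $1-K_\varphi$ is half the Hessian of $\mathcal F$. Put $\Theta(x)=\frac12\big(1-\sqrt{(1-x)_+}\big)$.

**Theorem 3 (the quantum correction).** If (G) holds, then
$$E_N(\alpha)=\alpha^2e_N-\Gamma+o(1),\qquad \Gamma=\lim_{\delta\downarrow0}\ \sup_{\mathcal F(\varphi)\le\delta}\operatorname{Tr}\Theta(K_\varphi)\in(0,\infty).$$
Condition (G) holds in each of the following cases:

1. $N=1$, with arbitrary $A,V$.
2. Fermions, with arbitrary $N,A,V$ and $|\nu|<\nu_0$, for some $\nu_0=\nu_0(N,A,V)>0$.
3. Symmetric wave functions, with arbitrary $N,\nu$, $A=0$ and $V\in L^2+L^\infty$.

Case 3 includes the usual singlet bipolaron at every repulsion strength. We do not verify (G) for fermions with $N\ge2$ and general $\nu$; Theorems 1 and 2 do not need it. We claim no rate in Theorem 3.

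**Method.** A Gaussian transport inequality splits the phonon field into a classical part and a small vacuum fluctuation. This proves Theorem 2 and confines the field near approximate minimizers. There we bound the phonon energy by completing a square with a nonlinear vector field, whose divergence is bounded independently of the number of modes.

In Sections 2 and 3, constants depend only on $V,\nu$ unless written $C_N$. From Section 4 on they may depend on $N,A,V,\nu$.

## 2. Preliminaries

### 2.1 Electronic estimates

Let $\psi$ be a unit vector with density $\rho$, and let $I=\sum_{i<j}\langle\psi,|x_i-x_j|^{-1}\psi\rangle$. We use three standard inequalities [LS]:

- the diamagnetic and Hoffmann-Ostenhof bound $\|\sqrt\rho\|_{H^1}\le\|\psi\|_S$;
- the Lieb–Oxford bound $I\ge\frac12\|\sigma_\psi\|^2-1.68\int\rho^{4/3}$;
- for fermions, the Lieb–Thirring bound $\int\rho^{5/3}\le C\|\psi\|_S^2$, with $C$ independent of $A$.

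Put $\Lambda(\psi)=\|\psi\|_S^2+\int\rho^{3/2}$. Note that $\Lambda(\psi)\ge N$.

**Lemma 4.** For unit vectors, $\mathcal E(\psi)\ge c_0\Lambda(\psi)-C_0N^s$ with $c_0>0$, and $\Lambda(\psi)\le C_N\|\psi\|_S^2$. Moreover,
$$S+\|\varphi\|^2\le C_N(g_\varphi+1)\qquad(\varphi\in\mathfrak h). \tag{3}$$

*Proof.* The hypothesis on $V$ gives
$$\mathcal E(\psi)\ge\tfrac12\|\psi\|_S^2-CN+\nu I-\|\sigma_\psi\|^2 .$$
We also have the Coulomb–Sobolev inequality of P.-L. Lions,
$$\int\rho^{3/2}=\langle G\rho,G^{-1}\sqrt\rho\rangle\le\|\sigma_\psi\|\,\|\psi\|_S . \tag{4}$$
Hardy's inequality gives $I+\|\sigma_\psi\|^2\le CN^{3/2}\|\psi\|_S$. This proves the case $s=3$ and the upper bound on $\Lambda$. Together with (1), it proves (3).

Splitting at $|x-y|=r$, using Hölder's inequality and optimizing in $r$ gives
$$\sup_x\int\frac{\rho(y)}{|x-y|}\,dy\le CN^{1/6}\Big(\int\rho^{5/3}\Big)^{1/2}.$$
For fermions, apply this and Lieb–Thirring to $\psi$, and to $\psi$ with one coordinate fixed. The result is $I+\|\sigma_\psi\|^2\le CN^{7/6}\|\psi\|_S$, which gives $s=7/3$.

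For $\nu\ge2$ and any $\tau>0$, Lieb–Oxford gives
$$\nu I-\|\sigma_\psi\|^2\ge(\nu/2-1)\|\sigma_\psi\|^2-\tau\int\rho^{3/2}-C_\tau N .$$
The integral is controlled by (4) if $\nu>2$, and by Lieb–Thirring for fermions. This gives $s=1$. ∎

The next lemma is a form of the Lieb–Yamazaki commutator estimate [LY]. Let $z_f=(1-\Delta)^{-1}Gf$ and $Z_f=(z_f,\nabla z_f)$. For every orthonormal basis $(f_i)$ of $\mathfrak h$ and every $x$,
$$\sum_i|Z_{f_i}(x)|^2=\frac{4\pi}{(2\pi)^3}\int\frac{dk}{k^2(1+k^2)}=1 . \tag{5}$$

**Lemma 5.** If $\|\psi\|=1$, $\rho_\psi$ vanishes outside $\Omega$, and $p\ge6$, then
$$|\langle f,\sigma_\psi\rangle|\le2\|Z_f\|_{L^p(\Omega)}\,\Lambda(\psi)^{1-1/p}. \tag{6}$$
For all $\psi\in\mathcal Q$,
$$\sum_i\|S^{-1/2}W_{f_i}\psi\|^2\le C_N\|\psi\|_S^2 . \tag{7}$$
In particular, $\pm W_f\le C_N\|f\|S$.

*Proof.* We have $\langle f,\sigma_\psi\rangle=\int(z_f\rho+\nabla z_f\cdot\nabla\rho)$. By Hölder's inequality its modulus is at most
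$$2\|Z_f\|_{L^p(\Omega)}\Big(\int\rho^{p/(p-2)}\Big)^{1/2-1/p}\|\sqrt\rho\|_{H^1}.$$
Since $\rho^{p/(p-2)}\le\rho+\rho^{3/2}$, this gives (6).

The same integration by parts, with $\nabla_j(\bar\phi\psi)=\overline{iD_j\phi}\,\psi+\bar\phi\,iD_j\psi$, gives
$$\|S^{-1/2}W_f\psi\|\le\sum_j\Big(2\big\||Z_f(x_j)|\psi\big\|+\big\||Z_f(x_j)|D_j\psi\big\|\Big).$$
Now (5) yields (7). ∎

### 2.2 Localization preserving the statistics

We use a variant of the Lieb–Loss localization employed in [AH]. Let $\chi_\ell$ be the normalized Dirichlet ground state of the ball of radius $\ell$ in $\mathbb R^3$. For $X,Y\in\mathbb R^{3N}$ put
$$\Xi_Y(X)=\Big(\frac1{N!}\sum_{\pi\in S_N}\prod_j\chi_\ell(x_j-y_{\pi(j)})^2\Big)^{1/2}.$$
This function is symmetric and Lipschitz in $X$, and $\int\Xi_Y^2\,dY=1$. By Cauchy–Schwarz, $\int|\nabla_X\Xi_Y|^2dY\le\pi^2N\ell^{-2}$. The IMS formula therefore gives
$$\int\langle\Xi_Y\psi,h_\varphi\Xi_Y\psi\rangle\,dY\le\langle\psi,h_\varphi\psi\rangle+\pi^2N\ell^{-2}\|\psi\|^2 . \tag{8}$$

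### 2.3 The Gaussian representation

Set $t=1/(4\alpha^2)$. For a finite-dimensional subspace $\mathfrak k\subset\mathfrak h$, let $\mu$ be the centered Gaussian measure on $\mathfrak k$ with covariance $t\cdot\mathrm{Id}$.

Rescale lengths by $\alpha$ and use the Schrödinger representation of Fock space. States whose phonons lie in $\mathfrak k+i\mathfrak k$ become functions $\Psi\in L^2(\mathfrak k,\mu;\mathcal H)$. The operator $-(a(f)+a^*(f))/(2\alpha)$ becomes multiplication by $\langle f,\varphi\rangle$, and the number operator has the form $t\int\|\nabla\Psi\|^2d\mu$. The Hamiltonian divided by $\alpha^2$ has the form
$$q(\Psi)=\int\Big(\langle\Psi(\varphi),h_\varphi\Psi(\varphi)\rangle+4t^2\|\nabla\Psi(\varphi)\|^2\Big)d\mu(\varphi).$$
As $\mathfrak k$ varies, the polynomials $\Psi:\mathfrak k\to\mathcal Q$ form a form core. Hence $\alpha^{-2}E_N(\alpha)$ is the infimum of $q$ over normalized polynomials.

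For upper bounds, fix $\varphi_0\in\mathfrak h$, adjoin it to $\mathfrak k$ if necessary, and substitute
$$\Psi(\varphi)=\Phi(\varphi-\varphi_0)\exp\Big(\frac{\langle\varphi_0,\varphi\rangle}{2t}-\frac{\|\varphi_0\|^2}{4t}\Big).$$
Gaussian integration by parts gives
$$-\frac{\Delta_N(\alpha)}{\alpha^2}\int\|\Phi\|^2d\mu\le\int\Big(\big\langle\Phi,(g_{\varphi_0}-2W_v+2\langle\varphi_0,v\rangle)\Phi\big\rangle+4t^2\|\nabla\Phi\|^2\Big)d\mu(v). \tag{9}$$

For lower bounds, call $(\mathcal X,\mathfrak k)$ an *admissible pair* if:

- $\mathcal X\subset\mathcal Q$ is a nonzero finite-dimensional space of functions vanishing outside $\Omega^N$, where $\Omega$ is a union of $N$ balls of radius $\alpha^2$;
- $\mathfrak k\subset\mathfrak h$ is finite-dimensional and contains $\sigma_\psi$ for every $\psi\in\mathcal X$.

Given a normalized polynomial $\Psi$, apply (8) with $\ell=\alpha^2$. Some nonzero $\Xi_Y\Psi$ has Rayleigh quotient at most $q(\Psi)+\pi^2N\alpha^{-4}$. Its values span a space $\mathcal X$ as above. Enlarging $\mathfrak k$ does not change its energy, because $h_\varphi$ is affine in $\varphi$. Hence
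$$\alpha^{-2}E_N(\alpha)\ge\inf q(\Psi)-\pi^2N\alpha^{-4}, \tag{10}$$
where the infimum runs over admissible pairs and normalized polynomials $\Psi:\mathfrak k\to\mathcal X$. **All constants below are independent of $\alpha$ and of the admissible pair.**

Finally, let $u$ be locally Lipschitz with $\int u^2d\mu=1$. Talagrand's transport inequality [T] and Gross's logarithmic Sobolev inequality [Gr] provide random vectors $\varphi,\eta$, with laws $u^2\mu$ and $\mu$, such that
$$\mathbb E\|\varphi-\eta\|^2\le2t\int u^2\log u^2\,d\mu\le4t^2\int|\nabla u|^2d\mu . \tag{11}$$

## 3. Proof of Theorem 2

Fix an admissible pair. Put $p=6+\log\alpha$ and $\zeta(\eta)=2N^{-1/p}\|Z_\eta\|_{L^p(\Omega)}$. Under $\mu$, the components of $Z_\eta(x)$ are centered Gaussians. By (5) their variances sum to at most $t$, so $\int|Z_\eta(x)|^pd\mu\le(pt)^{p/2}$. Since $|\Omega|\le CN\alpha^6$,
$$\|\zeta\|_{L^p(\mu)}\le\varepsilon:=C\alpha^{-1}\sqrt{\log(2\alpha)} . \tag{12}$$

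Let $\Psi:\mathfrak k\to\mathcal X$ be a normalized polynomial and $u(\varphi)=\|\Psi(\varphi)\|$. Then $|\nabla u|\le\|\nabla\Psi\|$. Take the coupling (11) and put $\psi=\Psi(\varphi)/u(\varphi)$. Write $\bar{\mathcal E}=\mathbb E\,\mathcal E(\psi)$ and $\bar\Lambda=\mathbb E\,\Lambda(\psi)$. By (1), (6) and Hölder's inequality,
$$
q(\Psi)\ge\mathbb E\big[\langle\psi,h_{\varphi-\eta}\psi\rangle+\|\varphi-\eta\|^2-2\langle\eta,\sigma_\psi\rangle\big]
\ge\bar{\mathcal E}-2\varepsilon N^{1/p}\bar\Lambda^{1-1/p}.
$$
We have $\bar{\mathcal E}\ge e_N$, and $N\le\bar\Lambda\le(\bar{\mathcal E}+C_0N^s)/c_0$ by Lemma 4. If $2\varepsilon\le c_0$, it follows that
$$q(\Psi)\ge e_N-\frac{2\varepsilon}{c_0}\big(e_N+C_0N^s\big).$$
Otherwise $\alpha$ and $p$ are bounded. Young's inequality then gives $q(\Psi)\ge\bar{\mathcal E}-c_0\bar\Lambda-CN\ge-CN^s$. In both cases (10) proves the theorem. ∎

## 4. There are boundedly many low-energy states

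From now on $N$ is fixed. Localizing at scale $\ell$ costs energy of order $\ell^{-2}$, whereas displacing a unit charge of that size costs field energy of order $\ell^{-1}$. This comparison yields the next lemma for arbitrary external fields.

For a ball $B\subset\mathbb R^{3N}$, let $\tilde B$ be the union of its images under permutations of the particles.

**Lemma 6.** There are $\kappa,R_0,M>0$ with the following properties for every $\varphi\in\mathfrak h$.

(a) There is a ball $B$ of radius $R_0$ such that every unit vector with $\langle\psi,g_\varphi\psi\rangle\le\kappa$ satisfies $\int_{\tilde B}|\psi|^2\ge1-\frac1{4N}$. In particular, $\rho_\psi$ has mass at most $1/4$ outside a union of $N$ balls of radius $R_0$.

(b) Every subspace on which $g_\varphi\le\kappa$ has dimension at most $M$.

*Proof.* (a) Let $\ell$ be large, depending only on $N$, and let $\kappa=\ell^{-2}$. Call $Y$ *good* if some unit vector $\phi\in\mathcal Q$, vanishing where $\Xi_Y=0$, satisfies $\|\sigma_\phi-\varphi\|^2\le\ell^{-3/2}$.

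Let $Y,Y'$ be good, with vectors $\phi,\phi'$. Join two of the $2N$ points $y_i,y_j'$ if their distance is at most $3\ell$. For a connected component $\mathcal C$ of this graph, put
$$\xi(x)=\min\{1,(2-\operatorname{dist}(x,\mathcal C)/\ell)_+\}.$$
This function equals $1$ within distance $\ell$ of $\mathcal C$ and vanishes within distance $\ell$ of the other points. Hence
$$\big|\#\{i:y_i\in\mathcal C\}-\#\{j:y'_j\in\mathcal C\}\big|=\Big|\int\xi(\rho_\phi-\rho_{\phi'})\Big|\le\|\nabla\xi\|\,\|\sigma_\phi-\sigma_{\phi'}\|\le C\ell^{1/2}\ell^{-3/4}<1 .$$
So the two counts agree. After a permutation, $|y_j-y_j'|\le6N\ell$ for all $j$. Center $B$ at a good point, if there is one, and take $R_0=\sqrt N(6N+1)\ell$. Then $\Xi_Y$ vanishes outside $\tilde B$ for every good $Y$.

Now let $\langle\psi,g_\varphi\psi\rangle\le\kappa$ and $\psi_Y=\Xi_Y\psi/\|\Xi_Y\psi\|$. By (1) and (8),
$$\int\|\sigma_{\psi_Y}-\varphi\|^2\,\|\Xi_Y\psi\|^2dY\le(1+\pi^2N)\ell^{-2}.$$
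The measure $\|\Xi_Y\psi\|^2dY$ is a probability measure. By Markov's inequality, $Y$ is good outside a set of measure at most $(1+\pi^2N)\ell^{-1/2}\le1/(4N)$. Since $|\psi|^2=\int|\Xi_Y\psi|^2dY$, this proves (a).

(b) By (3), these vectors satisfy $\|\psi\|_S\le C$. Also $\|\psi-e^{-\tau S}\psi\|\le\sqrt\tau\,\|\psi\|_S$. For a fixed small $\tau$, part (a) therefore gives $\|\mathbf 1_{\tilde B}e^{-\tau S}\psi\|\ge1/2$. The diamagnetic inequality $|e^{-\tau S}\psi|\le e^{\tau\Delta}|\psi|$ [S] gives
$$\|\mathbf 1_{\tilde B}e^{-\tau S}\|_{\rm HS}^2\le|\tilde B|(8\pi\tau)^{-3N/2}.$$
Summing over an orthonormal family proves (b). ∎

## 5. Reduction to the construction of a vector field

Fix an admissible pair. Electronic operators are now compressed to $\mathcal X$ as forms. For $\varphi,\eta\in\mathfrak k$ define
$$\lambda(\varphi)=\min\operatorname{spec}h_\varphi|_{\mathcal X},\qquad \hat h_\varphi=h_\varphi-\lambda(\varphi),\qquad F(\varphi)=\lambda(\varphi)+\|\varphi\|^2-e_N\ge\mathcal F(\varphi),$$
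$$|\eta|_*=\max_{0\ne\psi\in\mathcal X}\frac{|\langle\psi,W_\eta\psi\rangle|}{\|\psi\|_S^2}.$$
Since $W_\eta$ is Hermitian, $|\langle\phi,W_\eta\psi\rangle|\le|\eta|_*\|\phi\|_S\|\psi\|_S$ on $\mathcal X$. Lemmas 4 and 5 and (12) give
$$|\eta|_*\le C\|\eta\|,\qquad\int|\eta|_*\,d\mu\le C\varepsilon . \tag{13}$$
The relevant region is the open set
$$\mathcal G_\delta=\{\varphi\in\mathfrak k:\ |\varphi-\varphi_0|_*<\delta\ \text{ for some }\varphi_0\in\mathfrak k\text{ with }F(\varphi_0)\le\delta\}.$$

**Lemma 7.** There is $\delta_0\in(0,1)$ such that for $\varphi\in\mathcal G_{\delta_0}$ we have $|\varphi|_*\le C$ and $cS\le\hat h_\varphi+1\le CS$, and $\hat h_\varphi$ has at most $M$ eigenvalues in $[0,\kappa/2]$.

*Proof.* Let $\varphi_0$ be as in the definition of $\mathcal G_\delta$. By (3), $\|\varphi_0\|\le C$. Hence $|\varphi|_*\le C$ and $cS\le g_{\varphi_0}+1\le CS$. It follows that $\pm2W_{\varphi-\varphi_0}\le C\delta(g_{\varphi_0}+1)$. So the lowest eigenvalue of $g_{\varphi_0}-2W_{\varphi-\varphi_0}$ is $O(\delta)$, and
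$$\pm(\hat h_\varphi-g_{\varphi_0})\le C\delta(g_{\varphi_0}+1).$$
Take $\delta$ small and use Lemma 6(b). ∎

**Proposition 8.** Fix $\delta\in(0,1)$ and $\beta\ge0$. Suppose that for every admissible pair there is a locally Lipschitz map $m:\mathcal G_\delta\to\mathfrak k$ with
$$\|\varphi-m(\varphi)\|^2\le F(\varphi),\qquad\operatorname{div}m\le2\beta\quad\text{a.e.} \tag{14}$$
Then $\Delta_N(\alpha)\le\beta+C_\delta\alpha^{-2}$ for all sufficiently large $\alpha$.

*Proof.* For $u=\|\Psi(\cdot)\|$ we have $q(\Psi)-e_N\ge Q(u)$, where
$$Q(u)=\int\big((\lambda-e_N)u^2+4t^2|\nabla u|^2\big)d\mu .$$
By approximation it suffices to bound $Q$ on compactly supported Lipschitz functions.

Let $r(\varphi)$ be the $|\cdot|_*$-distance to $\{F\le\delta\}$, with $r=\infty$ if this set is empty. By (13), $\min(r,1)$ is $C$-Lipschitz. An IMS partition gives $u_1^2+u_2^2=u^2$, with $u_1$ supported in $\{r\le\delta/2\}$ and $u_2$ in $\{r\ge\delta/4\}$, such that
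$$Q(u)\ge Q(u_1)+Q(u_2)-C_\delta t^2\int u^2d\mu .$$

*The inner part.* Expand $\int|2t\nabla u_1-mu_1|^2d\mu\ge0$ and integrate by parts, as in the usual proof of Hardy's inequality. This gives
$$4t^2\int|\nabla u_1|^2d\mu\ge\int\big(2\langle\varphi,m\rangle-\|m\|^2-2t\operatorname{div}m\big)u_1^2\,d\mu .$$
Therefore
$$Q(u_1)\ge\int\big(F-\|\varphi-m\|^2-2t\operatorname{div}m\big)u_1^2\,d\mu\ge-\beta\alpha^{-2}\int u_1^2\,d\mu .$$

*The outer part.* By (13), the closed set $\mathcal B=\{|\eta|_*\le C\varepsilon\}$ has $\mu(\mathcal B)\ge1/2$ for a suitable $C$. Let $d$ be the Euclidean distance to $\mathcal B$. The Gaussian Poincaré inequality gives $\operatorname{Var}_\mu d\le t$, and Cauchy–Schwarz gives $(\int d\,d\mu)^2\le\frac12\int d^2d\mu$. Hence $\int d^2d\mu\le2t$.

Since $d(\varphi)\le\|\varphi-\eta\|+d(\eta)$, we have $(1-\alpha^{-1})d(\varphi)^2\le\|\varphi-\eta\|^2+\alpha\,d(\eta)^2$. Thus (11) yields
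$$4t^2\int|\nabla u_2|^2d\mu\ge\int\big((1-\alpha^{-1})d^2-(2\alpha)^{-1}\big)u_2^2\,d\mu .$$

For $\varphi\in\operatorname{supp}u_2$, write $\varphi=\varphi_0+\eta$ with $\eta\in\mathcal B$ and $\|\varphi_0\|=d(\varphi)$. For large $\alpha$ we have $|\eta|_*<\delta/4$, so $F(\varphi_0)>\delta$. By (3),
$$\lambda(\varphi)-e_N+(1-\alpha^{-1})d(\varphi)^2=\min\operatorname{spec}\big(g_{\varphi_0}-2W_\eta-\alpha^{-1}\|\varphi_0\|^2\big)\ge(1-C\varepsilon)\delta-C\varepsilon .$$
Hence $Q(u_2)\ge0$ for large $\alpha$. Now use (10). ∎

## 6. Proof of Theorem 1

### 6.1 The bound $\Delta_N\le C$

The natural choice $m=-\frac12\nabla\lambda$ can be discontinuous where eigenvalues cross. We regularize it by a convex minimization over mixed states, in the spirit of Moreau's proximal map [Mo].

For a density matrix $\gamma$ on $\mathcal X$, define $\sigma_\gamma\in\mathfrak k$ by linearity, and put $\mathcal E(\gamma)=\operatorname{Tr}T\gamma-\|\sigma_\gamma\|^2$. By concavity, $\mathcal E(\gamma)\ge e_N$. Fix a small $\delta\in(0,1)$. Given $\varphi\in\mathfrak k$, let $\gamma$ minimize
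$$J_\varphi(\gamma)=\mathcal E(\gamma)-e_N+(1+\delta)\|\varphi-\sigma_\gamma\|^2=\operatorname{Tr}h_{(1+\delta)\varphi}\gamma+\delta\|\sigma_\gamma\|^2+\text{const}. \tag{15}$$
This functional is convex, and strictly convex in $\sigma_\gamma$. So $m(\varphi):=\sigma_\gamma$ is uniquely determined.

**Step 1: the first condition in (14).** Let $\psi$ be a ground state of $h_\varphi$. By (1),
$$(1+\delta)\|\varphi-m\|^2\le J_\varphi(\gamma)\le J_\varphi(|\psi\rangle\langle\psi|)\le(1+\delta)F(\varphi).$$

**Step 2: Lipschitz continuity.** Put $\varphi'=(1+\delta)\varphi-\delta m$. The first-order condition for (15) says that $\gamma$ minimizes $\operatorname{Tr}h_{\varphi'}\gamma$. Thus $\gamma$ is supported in $\ker\hat h_{\varphi'}$.

Let $\gamma_1,m_1,\varphi_1'$ correspond to another point $\varphi_1$. Since $\operatorname{Tr}h_{\varphi_1'}(\gamma_1-\gamma)\le0$,
$$0\le\operatorname{Tr}\hat h_{\varphi'}\gamma_1\le2\langle\varphi_1'-\varphi',m_1-m\rangle=2(1+\delta)\langle\varphi_1-\varphi,m_1-m\rangle-2\delta\|m_1-m\|^2 . \tag{16}$$
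So $m$ is monotone and $(2/\delta)$-Lipschitz.

**Step 3: the spectrum at $\varphi'$.** Let $\varphi\in\mathcal G_\delta$. Since $|\varphi|_*\le C$, we have $(1+\delta)\varphi\in\mathcal G_{C\delta}$. By Lemma 7, a ground state $\psi$ of $h_{(1+\delta)\varphi}$ has $\|\psi\|_S\le C$. Comparing with this state in the last expression of (15) gives $\|m\|\le\|\sigma_\psi\|\le C$. Hence $\varphi'\in\mathcal G_{C\delta}$. We fix $\delta$ so that $C\delta\le\delta_0$ in both places.

Let $P=\mathbf 1_{[0,\kappa/2]}(\hat h_{\varphi'})$ and $P^\perp=1-P$. By Lemma 7, the range of $P$ has an orthonormal basis $(\psi_j)$ of at most $M$ vectors with $\|\psi_j\|_S\le C$, and
$$\|P^\perp\phi\|_S^2\le C\langle\phi,\hat h_{\varphi'}\phi\rangle\qquad(\phi\in\mathcal X).$$
By (7), the quadratic form $n(v)^2=\sum_j\|S^{-1/2}W_v\psi_j\|^2$ has trace at most $C$.

**Step 4: the divergence.** The subspace $\mathfrak k_0=\{v\in\mathfrak k:PW_vP=0\}$ has codimension at most $M^2$. For unit vectors $v\in\mathfrak k_0$ and $\phi\in\mathcal X$,
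$$|\langle\phi,W_v\phi\rangle|\le2n(v)\|P^\perp\phi\|_S+C\|P^\perp\phi\|_S^2 .$$
Also $\langle v,m\rangle=0$, because $\gamma=P\gamma P$. Averaging over the eigenvectors of $\gamma_1$ gives
$$|\langle v,m_1-m\rangle|\le Cn(v)\big(\operatorname{Tr}\hat h_{\varphi'}\gamma_1\big)^{1/2}+C\operatorname{Tr}\hat h_{\varphi'}\gamma_1 .$$

Take $\varphi_1=\varphi+\tau v$ with $\tau>0$, and put $a_\tau=\langle v,m_1-m\rangle/\tau\ge0$. By (16), $\operatorname{Tr}\hat h_{\varphi'}\gamma_1\le4\tau^2a_\tau$. Therefore
$$a_\tau\le Cn(v)\sqrt{a_\tau}+C\tau a_\tau .$$
Letting $\tau\downarrow0$ gives $\langle v,\partial_vm\rangle\le Cn(v)^2$ wherever $m$ is differentiable.

Sum this over an orthonormal basis of $\mathfrak k_0$, and use the Lipschitz bound on its orthogonal complement. We obtain
$$\operatorname{div}m\le C+2M^2/\delta\qquad\text{a.e. on }\mathcal G_\delta .$$
Proposition 8 gives $\Delta_N(\alpha)\le C$ for large $\alpha$. Theorem 2 covers bounded $\alpha$.

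### 6.2 The bound $\Delta_N\ge c$

Here we work on the full electronic space. Let $\psi$ be a unit vector with $\mathcal E(\psi)-e_N\le\delta\le\kappa$, and put $\varphi_0=\sigma_\psi$. By Lemma 6, $\rho_\psi$ has mass at least $3/4$ in some ball of radius $R_0$.

Choose a translate $U$ of a fixed real function in $C_c^\infty(\mathbb R^3)$ so that $|\nabla U|\ge c$ on this ball and $f=G^{-1}U$ has norm one. Put $\xi=W_f-\langle f,\sigma_\psi\rangle$ and $\chi=\xi\psi$. Then $\chi\perp\psi$ and $\|\chi\|_S\le C$. Moreover,
$$c\le\int|\nabla\xi|^2|\psi|^2=-\int\xi\operatorname{div}(|\psi|^2\nabla\xi)\le C\|\chi\| .$$

Use $\Phi(yf)=\psi+\tau y\chi$, $y\in\mathbb R$, in (9). The right side is at most
$$\delta-4\tau t\|\chi\|^2+\tau^2t\langle\chi,g_{\varphi_0}\chi\rangle+4\tau^2t^2\|\chi\|^2\le\delta-ct$$
for a fixed small $\tau>0$. Since $\int\|\Phi\|^2d\mu\le C$, letting $\delta\downarrow0$ gives $\Delta_N(\alpha)\ge c$. ∎

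## 7. The asymptotic formula in Theorem 3

Assume (G). After decreasing $\kappa$, Lemmas 6 and 7 hold with $M=1$.

### 7.1 The response operator

Fix an admissible pair. On $\mathcal G_{\delta_0}$ the eigenvalue $\lambda(\varphi)$ is simple, hence smooth. Let $\psi$ be its normalized eigenvector and $R$ the reduced resolvent on $\mathcal X$. Define $K_\varphi^{\mathcal X}$ by (2) with these objects. It vanishes on $\mathfrak k^\perp$, since $W_f$ compresses to zero for $f\perp\mathfrak k$. With a suitable choice of phase, perturbation theory gives
$$\partial_v\psi=2RW_v\psi,\qquad\nabla\lambda=-2\sigma_\psi,\qquad\partial_v\sigma_\psi=K_\varphi^{\mathcal X}v . \tag{17}$$
Put $w=\varphi-\sigma_\psi$. We write $\|\cdot\|_1$ for the trace norm.

**Lemma 9.** Let $\varphi\in\mathcal G_{\delta_0}$, $K=K_\varphi^{\mathcal X}$ and $v\in\mathfrak k$.

(a) We have $\operatorname{Tr}K\le C$ and $\|Kv\|+\|\partial_vK\|_1\le C|v|_*$.

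(b) If $|v|_*\le c$, then
$$F(\varphi)\ge2\langle v,w\rangle-\|v\|^2+(1-C|v|_*)\langle v,Kv\rangle .$$

(c) If $\varphi_0\in\mathfrak h$ and $\mathcal F(\varphi_0)\le\delta$ with $\delta$ small, then $\operatorname{Tr}K_{\varphi_0}\le C$ and $\|K_{\varphi_0}\|\le1+C\delta^{1/3}$.

(d) If $\varphi_0\in\mathfrak k$ and $F(\varphi_0)\le\delta$ with $\delta$ small, there is an operator $K'\ge K_{\varphi_0}^{\mathcal X}$ with $\|K'-K_{\varphi_0}\|_1\le C\sqrt\delta$.

*Proof.* Let $\mathcal Y$ be $\mathcal X$ or $\mathcal Q$, regarded as a real Hilbert space with norm $\|\cdot\|_S$. For any $L^2$-normalized $\psi\in\mathcal Y$, consider the forms
$$a(\chi)=\big\langle\chi,(h_\varphi-\langle\psi,h_\varphi\psi\rangle)\chi\big\rangle+|\langle\psi,\chi\rangle|^2,\qquad b(\chi,f)=2\operatorname{Re}\big\langle\chi,(W_f-\langle f,\sigma_\psi\rangle)\psi\big\rangle .$$
Let $\mathsf A:\mathcal Y\to\mathcal Y$ and $\mathsf B:\mathfrak h\to\mathcal Y$ represent them. By (7), the map $\psi\mapsto\mathsf B$ is bounded and Lipschitz in Hilbert–Schmidt norm on bounded subsets of $\mathcal Q$. Whenever $\mathsf A\ge c$,
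$$\langle f,\mathsf B^*\mathsf A^{-1}\mathsf Bf\rangle=\sup_{\chi\in\mathcal Y}\big(2b(\chi,f)-a(\chi)\big). \tag{18}$$
If $\psi$ is the ground state on $\mathcal Y$, this supremum equals (2). In that case the gap gives $c\le\mathsf A\le C$, by Lemma 7 for $\mathcal Y=\mathcal X$, and by (3) for $\mathcal Y=\mathcal Q$ when $\mathcal F(\varphi)\le\kappa/2$.

(a) The formula $K=\mathsf B^*\mathsf A^{-1}\mathsf B$ gives the trace bound. On $\mathcal X$ we have $\|\mathsf Bv\|_S\le C|v|_*$. By (17), also $\|\partial_v\psi\|_S+|\partial_v\lambda|\le C|v|_*$. Hence $\|\partial_v\mathsf A\|+\|\partial_v\mathsf B\|_{\rm HS}\le C|v|_*$, and the other bounds follow.

(b) Put $\chi=-2RW_v\psi$ and $k=\langle v,Kv\rangle=\langle\chi,\hat h_\varphi\chi\rangle$. Then $\|\chi\|_S^2\le Ck\le C|v|_*^2$. With $\hat W=W_v-\langle v,\sigma_\psi\rangle$,
$$\langle\psi+\chi,(\hat h_\varphi+2\hat W)(\psi+\chi)\rangle=-k+2\langle\chi,\hat W\chi\rangle\le-(1-C|v|_*)k .$$
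Dividing by $1+\|\chi\|^2$ gives
$$\lambda(\varphi-v)\le\lambda(\varphi)+2\langle v,\sigma_\psi\rangle-(1-C|v|_*)k .$$
The claim now follows from $F(\varphi-v)\ge0$.

(c) The trace bound follows from (18) with $\mathcal Y=\mathcal Q$. The proof of (b) also works on $\mathcal Q$, with $\mathcal F$ and $\|v\|$ in place of $F$ and $|v|_*$. Average the resulting inequalities for $v=\pm\delta^{1/3}f$, where $\|f\|=1$. This gives $(1-C\delta^{1/3})\langle f,K_{\varphi_0}f\rangle\le1+\delta^{1/3}$.

(d) Let $\psi^{\mathcal X}$ and $\psi^{\mathcal Q}$ be the two ground states at $\varphi_0$. We have $\langle\psi^{\mathcal X},g_{\varphi_0}\psi^{\mathcal X}\rangle\le\delta$. So (G) and (3) give $\|\psi^{\mathcal X}-\psi^{\mathcal Q}\|_S\le C\sqrt\delta$ for suitable phases.

Define $K'$ by (18) with $\psi=\psi^{\mathcal X}$ and $\mathcal Y=\mathcal Q$. Its operators $\mathsf A$ and $\mathsf B$ differ from those for $\psi^{\mathcal Q}$ by $O(\sqrt\delta)$, in operator norm and Hilbert–Schmidt norm respectively. This gives the trace-norm estimate. Restricting the supremum in (18) to $\mathcal X$ gives $K'\ge K^{\mathcal X}_{\varphi_0}$. ∎

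### 7.2 The bound $\limsup\Delta_N\le\Gamma$

Write $(1-x)^{-1/2}=\sum_{k\ge0}b_kx^k$. The coefficients $b_k=4^{-k}\binom{2k}k$ decrease to zero. Put $p_n(x)=\sum_{k\le n}b_kx^k$ and
$$2\Theta_n(x)=1-(1-x)p_n(x)=\sum_{k=1}^n(b_{k-1}-b_k)x^k+b_nx^{n+1}.$$
The polynomial $\Theta_n$ is increasing on $[0,\infty)$ and satisfies
$$\Theta_n(x)\le\Theta(x)+b_nx\qquad(0\le x\le1). \tag{19}$$

Fix $n$, let $\delta$ be small depending on $n$, and put $\theta=1-\delta^{1/4}$. On $\mathcal G_\delta$ define
$$K=K_\varphi^{\mathcal X},\qquad L=p_n(\theta K),\qquad m=\varphi-Lw .$$
Given $\varphi\in\mathcal G_\delta$, let $\varphi_0$ be as in the definition of $\mathcal G_\delta$. By (1), $\|w(\varphi_0)\|\le\sqrt\delta$. The segment from $\varphi_0$ to $\varphi$ lies in $\mathcal G_\delta$. Integrating Lemma 9(a) along it gives
$$|w|_*\le C\sqrt\delta,\qquad\|K-K_{\varphi_0}^{\mathcal X}\|_1\le C\delta . \tag{20}$$

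*The first condition in (14).* For all $x\ge0$ we have $p_n(x)^2(1-x)\le1$. Hence $L^2(1-\theta K)\le1$. The vector $v=L^2w$ satisfies $|v|_*\le C_n\sqrt\delta$ by Lemma 9(a), so $1-C|v|_*\ge\theta$. Lemma 9(b) gives
$$F(\varphi)\ge\big\langle w,\big(2L^2-L^4(1-\theta K)\big)w\big\rangle\ge\|Lw\|^2=\|\varphi-m\|^2 .$$

*The divergence.* For an orthonormal basis $(f_i)$ of $\mathfrak k$, (17) gives
$$\operatorname{div}m=\operatorname{Tr}\big(1-L(1-K)\big)-\sum_i\langle f_i,(\partial_{f_i}L)w\rangle .$$
The last sum is a linear combination, with coefficients bounded by $1$, of the terms
$$\sum_i\langle K^jf_i,(\partial_{f_i}K)K^lw\rangle=\operatorname{Tr}\big(K^j\,\partial_{K^lw}K\big),\qquad j+l<n .$$
The equality holds because $K=-\frac12\nabla^2\lambda$ and third derivatives are symmetric. By Lemma 9(a) and (20), each term is $O_n(\sqrt\delta)$.

Replacing $\theta$ by $1$ changes the first trace by $O_n(\delta^{1/4})$. Using (20), Lemma 9(d) and the min-max principle, we obtain
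$$\tfrac12\operatorname{div}m\le\operatorname{Tr}\Theta_n(K_{\varphi_0})+C_n\delta^{1/4}\le\operatorname{Tr}\Theta(K_{\varphi_0})+Cb_n+C_n\delta^{1/4}.$$
The last step uses (19) and Lemma 9(c).

Since $\mathcal F(\varphi_0)\le\delta$, Proposition 8 yields
$$\limsup_{\alpha\to\infty}\Delta_N(\alpha)\le\sup_{\mathcal F(\varphi)\le\delta}\operatorname{Tr}\Theta(K_\varphi)+Cb_n+C_n\delta^{1/4}.$$
Let $\delta\downarrow0$ and then $n\to\infty$. Note that $\Gamma<\infty$, because $\Theta(x)\le x/2$.

### 7.3 The bound $\liminf\Delta_N\ge\Gamma$

We use a linearized version of the trial state in [FS], on the full electronic space. Let $\mathcal F(\varphi_0)\le\delta$, with ground state $\psi$ and reduced resolvent $R$. Let $\mathfrak k$ be spanned by finitely many orthonormal eigenvectors $f_i$ of $K_{\varphi_0}$, with eigenvalues $k_i$. Fix $\tau\in(0,1)$. For $v=\sum v_if_i$ put
$$\omega_i=\max\{\tau,\sqrt{(1-k_i)_+}\},\qquad\chi_v=2RW_v\psi,\qquad u(v)=\text{const}\cdot\exp\Big(\sum_i\frac{(1-\omega_i)v_i^2}{4t}\Big).$$
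Normalize $u$ in $L^2(\mu)$. Under $u^2\mu$ the $v_i$ are independent centered Gaussians with variances $t/\omega_i$. By the gap and Lemma 9(c),
$$\sum_i\big(1-\omega_i+\|\chi_{f_i}\|^2\big)\le C\sum_ik_i\le C .$$

Take $\Phi(v)=u(v)(\psi+\chi_v)$. We have $\chi_v\perp\psi$ and $2t\,\partial_iu=(1-\omega_i)v_iu$. Gaussian moment bounds therefore give
$$1\le\int\|\Phi\|^2d\mu\le1+C_\tau t,\qquad4t^2\int\|\nabla\Phi\|^2d\mu\le t\sum_i\frac{(1-\omega_i)^2}{\omega_i}+C_\tau t^2 .$$
In the first term on the right of (9), all contributions odd in $v$ integrate to zero. What remains is
$$\mathcal F(\varphi_0)\int\|\Phi\|^2d\mu-\int\langle v,K_{\varphi_0}v\rangle u^2d\mu=\mathcal F(\varphi_0)\int\|\Phi\|^2d\mu-t\sum_i\frac{k_i}{\omega_i}.$$
Since $1-k_i\le\omega_i^2$,
$$\frac{(1-\omega_i)^2-k_i}{\omega_i}\le-2(1-\omega_i)\le-4(1-\tau)\Theta(k_i).$$
Thus (9) gives
$$\Delta_N(\alpha)\ge(1-\tau)\sum_i\Theta(k_i)-\alpha^2\delta-C_\tau\alpha^{-2}.$$
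Exhaust the eigenvectors, take the supremum over $\varphi_0$, and let $\delta\downarrow0$. Then let $\alpha\to\infty$ and $\tau\downarrow0$. This proves $\Delta_N(\alpha)\to\Gamma$. By Theorem 1, $\Gamma>0$.

## 8. Verification of the gap condition

Let $\kappa$ be as in Lemma 6. Suppose that $\operatorname{rank}\mathbf 1_{[0,\delta]}(g_\varphi)\ge2$ for some $\varphi\in\mathfrak h$ and $\delta\le\kappa$. It suffices to show $\delta\ge c$, with $c>0$ independent of $\varphi$.

By Lemma 6 this spectral subspace is finite-dimensional. By (1) and (3), $\|\varphi\|\le C$, and its unit vectors satisfy
$$\|\psi\|_S\le C,\qquad\|\sigma_\psi-\varphi\|\le\sqrt\delta . \tag{21}$$

**Cases 1 and 2.** First consider fermions with $\nu=0$, which includes $N=1$. Then $h_\varphi$ is a sum of one-body operators. The spectral subspace is spanned by Slater determinants built from an orthonormal family of one-body eigenfunctions.

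Take two such determinants, and choose from each an orbital that the other lacks. Replace the orbital of higher energy by the other one. This produces two determinants in the subspace that differ in exactly one orbital. Call the two differing orbitals $\phi_1,\phi_2$.

Their normalized linear combinations have densities $\rho_0+|a_1\phi_1+a_2\phi_2|^2$, with $\rho_0$ fixed. Hence each of
$$n_1=|\phi_1|^2-|\phi_2|^2,\qquad n_2=2\operatorname{Re}\bar\phi_1\phi_2,\qquad n_3=2\operatorname{Im}\bar\phi_1\phi_2$$
is a difference of two such densities. By (21), $\|n_j\|_{\dot H^{-1}}\le C\sqrt\delta$. Sobolev's inequality gives $\|\nabla\rho\|_{3/2}\le2\|\sqrt\rho\|_6\|\nabla\sqrt\rho\|_2\le C$ for these densities, and hence $\|n_j\|_{\dot H^{1/2}}\le C$. Interpolation gives $\|n_j\|_2\le C\delta^{1/6}$.

Since $\sum_jn_j^2=(|\phi_1|^2+|\phi_2|^2)^2$, it follows that $\int|\phi_1|^4\le C\delta^{1/3}$. On the other hand, Lemma 6(a) shows that $|\phi_1|^2$ has mass at least $3/4$ in a set of bounded volume. So $\int|\phi_1|^4\ge c$, and $\delta\ge c$.

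For small $|\nu|$, Hardy's inequality and (3) give $e_N(\nu)\le e_N(0)+C|\nu|$ and
$$g_\varphi^{(\nu)}\ge(1-C|\nu|)\,g_\varphi^{(0)}-C|\nu| ,$$
uniformly in $\varphi$. By the min-max principle, (G) persists.

**Case 3.** The operator $g_\varphi$ is real, so the spectral subspace contains a two-dimensional space of real functions. On its unit circle the function $\|\psi_+\|^2-\|\psi_-\|^2$ is continuous and odd. Hence some unit vector $\psi$ has $\|\psi_\pm\|^2=1/2$.

By Lemma 6(a) and permutation symmetry, $\int_B\psi_\pm^2\ge1/(4\,N!)$. By (21), $\psi$ is bounded in $L^r(\mathbb R^{3N})$ for some $r>2$. Interpolation gives $\int_B\psi_\pm\ge c$.

Write $g_\varphi=-\Delta+\mathcal V$. Since $\|G\varphi\|_6\le C$, the potential $\mathcal V$ is a sum of one-body and pair potentials that are uniformly bounded in $L^2(\mathbb R^3)+L^\infty(\mathbb R^3)$. Along any Brownian bridge $X_\tau$ of duration one, therefore,
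$$\mathbb E|\mathcal V(X_\tau)|\le C(\tau(1-\tau))^{-3/4},$$
which is integrable on $(0,1)$. The Feynman–Kac formula and Jensen's inequality show that the kernel of $e^{-g_\varphi}$ is at least $c$ on $B\times B$. Since $|\psi|$ is symmetric and $g_\varphi\ge0$ on $\mathcal H$,
$$e^{-\delta}\le\langle\psi,e^{-g_\varphi}\psi\rangle=\langle|\psi|,e^{-g_\varphi}|\psi|\rangle-4\langle\psi_+,e^{-g_\varphi}\psi_-\rangle\le1-c .$$
Thus $\delta\ge c$. This completes the proof of Theorem 3. ∎
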